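# Particle representations for the $\Phi^4_3$ equation with boundary conditions on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for the dynamical $\Phi^4_3$ model, driven by space-time white noise, on every open subset $D$ of a three-dimensional torus, and hence on every bounded open subset of $\mathbb R^3$. Nothing is assumed about the boundary. With the counterterm of the periodic problem, the mollified equations converge for all time and come down from infinity, uniformly in $D$. The limit is represented by an infinite system of weighted Brownian particles whose weights are reset at the boundary. It is also the limit of finite systems of polynomial size. The dynamics has a unique invariant measure, which it approaches in total variation at an exponential rate independent of $D$ and of the initial condition. The boundary condition holds exactly at the points that satisfy Wiener's criterion, and critical perforation of $D$ shifts the mass. The proofs replace boundary regularity theory by estimates along the paths of the particles.

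## 1 Introduction

This paper concerns the stochastic quantization equation in three dimensions, written formally as
$$
\partial_tu=\Delta u-u^3+(m+\infty)u+\xi\ \text{ in }D,\qquad u=g\ \text{ on }\partial D,\qquad u(0)=h. \tag{1.1}
$$
Here $\xi$ is space-time white noise, $\infty$ stands for a divergent counterterm, and $D$ is an arbitrary open set.

The method goes back to Kurtz and Xiong [KX99], who represented solutions of nonlinear stochastic partial differential equations as weighted empirical measures
$$
V(t)=\lim_{n\to\infty}\frac1n\sum_{i=1}^nA_i(t)\delta_{X_i(t)}. \tag{1.2}
$$
Crisan, Janjigian and Kurtz [CJK18] imposed Dirichlet conditions by resetting the weight $A_i$ whenever the location $X_i$ visits the boundary. The Allen–Cahn and $\Phi^4_d$ equations were their motivating examples. Their theorems require a $C^2$ boundary and a noise of finite variance at each point, so they do not cover (1.1). Indeed, the integral of white noise along a path has infinite variance, and the solution of (1.1) is not a measure.

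On the torus, (1.1) was solved locally in time by Hairer [Hai14] (see also [CC18]) and globally by Mourrat and Weber [MW17]. Moinat and Weber [MoW20] proved interior bounds that do not depend on boundary conditions. Jagannath and Perkowski [JP23] reduced the equation to a random PDE by an exponential transformation of the kind used in [HL15]. We take their result as our starting point.

Much less is known when there is a boundary. Gerencsér and Hairer [GH19, GH22] developed regularity structures for boundary value problems, and solved the Dirichlet problem for (1.1) on a cube up to a random time. Barashkov and Gunaratnam [BG25] constructed $\Phi^4_3$ measures with boundary conditions on flat cylinders. Rough geometries have been treated for linear Anderson Hamiltonians [MZ22] and for equations that need only Wick renormalization [CY26]. We have not found global existence for (1.1) in the published literature even for the cube.

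The estimates of [GH19, GH22] are weighted by the distance to the boundary. On a general open set this distance says little, since parts of the boundary may be almost invisible to Brownian motion. Solutions of the heat equation need not even be continuous up to the boundary. Three observations take the place of those estimates.

First, nearness to the boundary can be measured by the time a particle has left before it exits. Whatever $D$ is, a particle spends at most $s$ units of time within time $s$ of its exit.

Second, the Gaussian part of the solution is a distribution in time, of regularity just below $-1/4$, with values in continuous functions of space. Since $D$ does not move, boundary data that oscillate quickly in time affect only particles that are about to exit.

Third, Itô's formula controls gradients in $L^1$ along the path. This is enough to multiply the solution and its gradient by the distributions that occur in [JP23].

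As a result, the only renormalized objects we need are those of the periodic problem, and all open sets are treated on a single event of probability one.

## 2 Basic conditions and statement of main theorems

Let $\mathbb T=(\mathbb R/\mathbb Z)^3$. The side length plays no role here or in [JP23], so the results apply to every bounded open subset of $\mathbb R^3$. The following condition is in force throughout.

**Condition 2.1.**

a) $D$ is an open subset of $\mathbb T$, $m\in\mathbb R$, and $g\in C(\mathbb T)$.

b) $W$ is Gaussian white noise on $\mathbb T\times\mathbb R$.

c) $\rho$ is a smooth, even, compactly supported probability density, $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$, and $\xi_\varepsilon(t,x)\,dt=\int\rho_\varepsilon(x-y)W(dy,dt)$.

Fix $T>0$, $\kappa=0.01$ and $\alpha=0.51$. Let $\Delta_j$, $j\ge0$, be the Littlewood–Paley blocks on $\mathbb T$, and let $\|f\|_r=\sup_j2^{jr}\|\Delta_jf\|_\infty$ be the norm of $\mathcal C^r$. For time-dependent $f$, these norms include a supremum over time. We use the standard heat semigroup estimates in these spaces, and the continuity of multiplication $\mathcal C^r\times\mathcal C^{r'}\to\mathcal C^r$ for $r<0<r+r'$ [BCD11]. Let $\mathcal E$ be the closure of the smooth functions in $\mathcal C^{-\alpha}$.

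Write $L=\partial_t-\Delta$ and $P_t=e^{t\Delta}$. Let $B$ be Brownian motion with generator $\Delta$, and let $\sigma$ be its exit time from $D$. For $x\in D$ set
$$
P^D_th(x)=\mathbb E_x[h(B_t);\sigma>t],\qquad
\mathcal H\gamma(t,x)=\mathbb E_x[\gamma(t-\sigma,B_\sigma);\sigma\le t],\qquad
GF(t)=\int_0^tP^D_{t-s}F(s)\,ds .
$$
Functions on $D$ are extended by zero. For bounded data, $P^Dh$ and $\mathcal H\gamma$ are smooth and caloric (annihilated by $L$) in $(0,T]\times D$. In particular $\mathbb P_x(\sigma=t)=0$ for $t>0$.

Let $C_\varepsilon=O(\varepsilon^{-1})$ be the counterterm of the periodic problem, and put $\mathcal N_\varepsilon(u)=(C_\varepsilon+m)u-u^3$. For bounded $h$, the mollified Dirichlet problem is
$$
u^D_\varepsilon=\Psi^D_\varepsilon+w^D_\varepsilon,\qquad
\Psi_\varepsilon^D=G\xi_\varepsilon,\qquad
w^D_\varepsilon=P^Dh+\mathcal Hg+G\mathcal N_\varepsilon(u^D_\varepsilon). \tag{2.1}
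$$
Let $\Xi_\varepsilon$ be the stationary solution of $(L+1)\Xi_\varepsilon=\xi_\varepsilon$ on $\mathbb T$. The strong Markov property and the stochastic Fubini theorem give, in $D$,
$$
\Psi^D_\varepsilon=\Xi_\varepsilon-\mathcal H\Xi_\varepsilon-P^D\Xi_\varepsilon(0)+G\Xi_\varepsilon. \tag{2.2}
$$
We use this version, which is defined for all $D$ at once. Since $\mathcal N_\varepsilon'$ is bounded above, (2.1) has a unique bounded solution on $[0,T]$. For each $D$ and $t$, the Gaussian field $\Psi_\varepsilon^D(t)$ converges in probability in $\mathcal E$ to a limit $\Psi^D(t)$ (Lemma A.2). Our main theorem concerns the nonlinear part.

**Theorem 2.2.**

a) There are random variables $M_\varepsilon$, bounded in probability as $\varepsilon\to0$, such that for all open $D$ and all bounded $h$,
$$
\|w^D_\varepsilon(t)\|_\infty\le M_\varepsilon t^{-1/2},\qquad 0<t\le T .
$$

b) Almost surely, for every open $D$ and every $h\in\mathcal E$ there is a continuous function $w^D$ on $(0,T]\times D$, independent of $\rho$, with the following property. If (2.1) is started from bounded functions $h_\varepsilon$ that converge to $h$ in $\mathcal E$, then
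$$
\sup_D\ \sup_{0<t\le T}t^{1/3}\|w^D_\varepsilon(t)-w^D(t)\|_\infty\longrightarrow0\quad\text{in probability.}
$$
In the same norm, $w^D$ is a locally Lipschitz function of $h\in\mathcal E$.

The convergence means that the supremum is dominated by random variables tending to zero in probability. We call $u^D=\Psi^D+w^D$ the solution of (1.1).

To define the weights, we need the following result on the periodic problem.

**Proposition 2.3** ([JP23, Section 2 and Appendix]). There are random continuous functions $Z_{0,\varepsilon},Z_{1,\varepsilon},Z_{2,\varepsilon}$ and $C^{1,2}$ functions $Y_\varepsilon,R_\varepsilon$ on $[0,T]\times\mathbb T$, determined by $W$, with the following properties.

a) Omit the index $\varepsilon$ and set $a=e^{-6Y}$, $b=-6\nabla Y$. The substitution $u=\Xi+R+e^{-3Y}v$ gives the pointwise identity
$$
e^{3Y}\big(Lu-\mathcal N(u)-\xi\big)=Lv-F(v),\qquad F(v)=b\cdot\nabla v+\sum_{l=0}^2Z_lv^l-av^3 .
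$$

b) In probability and uniformly in time, $\Xi_\varepsilon$ and the $Z_{l,\varepsilon}$ converge in $\mathcal C^{-\alpha}$, $Y_\varepsilon$ converges in $\mathcal C^{1-\kappa}$, $LY_\varepsilon$ converges in $\mathcal C^{-1-\kappa}$, and $R_\varepsilon$ converges in $C(\mathbb T)$. The limits $\Xi,Z_l,Y,R$ do not depend on $\rho$.

Here $(L+1)Y_\varepsilon$ is the Wick square of $\Xi_\varepsilon$. We start the construction of [JP23] at time $-1$, so that its initial time plays no role. That paper takes $m=-1$. Other values add $m+1$ to $Z_1$ and $(m+1)e^{3Y}(\Xi+R)$ to $Z_0$.

Let the locations $X_i$ be independent stationary Brownian motions on $\mathbb T$, with generator $\Delta$ and independent of $W$. Following [CJK18], set
$$
\tau_i(t)=0\vee\sup\{s\le t:X_i(s)\notin D\}.
$$
Only the path after $\tau_i(t)$ will matter, so no reflection is needed. We say that weights $\{A_i\}$ *represent* a continuous function $f$ if, for each $t\in(0,T]$ and each bounded Borel $\varphi$ vanishing off $D$,
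$$
\lim_{n\to\infty}\frac1n\sum_{i=1}^nA_i(t)\varphi(X_i(t))=\int_Df(t,x)\varphi(x)\,dx\quad\text{a.s.}
$$

Using the limits in Proposition 2.3, define
$$
v_0=e^{3Y(0)}\big(h-\Xi(0)-R(0)\big),\qquad \gamma=e^{3Y}(g-\Xi-R),\qquad \Gamma(t)=\int_0^t\big(\gamma(s)-P_sv_0\big)ds, \tag{2.3}
$$
$$
F_j(v)=\Delta_{\le j}b\cdot\nabla v+\sum_{l=0}^2(\Delta_{\le j}Z_l)\,v^l-av^3. \tag{2.4}
$$
We will see that $\Gamma$ is a continuous function, although $\gamma$ is only a distribution. Each particle carries two weights,
$$
A_i^\partial(t)=\Gamma\big(\tau_i(t),X_i(\tau_i(t))\big),\qquad
A_i(t)=\lim_{j\to\infty}\int_{\tau_i(t)}^tF_j(v)(s,X_i(s))\,ds. \tag{2.5}
$$
The particles interact through
$$
v=P_tv_0+\partial_tk+z,\qquad\text{where $\{A_i^\partial\}$ represent $k$ and $\{A_i\}$ represent $z$.} \tag{2.6}
$$
The function $z$ is sought in a Banach space $\mathcal Z$ of bounded continuous functions, defined in Section 3.

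**Theorem 2.4.** Let $D$ be open and $h\in\mathcal E$. The weights $A_i^\partial$ represent $k=\mathcal H\Gamma$. For every $\sigma(W)$-measurable random function $z$ with values in $\mathcal Z$, the limit in (2.5), formed with $v=P_tv_0+\partial_tk+z$, exists in probability. Up to null sets, exactly one such $z$ is represented by its own weights. For this solution of (2.5)–(2.6),
$$
u^D=\Xi+R+e^{-3Y}v\quad\text{in }(0,T]\times D .
$$

The solution can also be approximated by finite systems that use no transformation. Let $\bar{\mathcal N}_\varepsilon(r)=\mathcal N_\varepsilon((r\wedge\varepsilon^{-1})\vee(-\varepsilon^{-1}))$. For $1\le i\le n$, set
$$
\begin{aligned}
A^n_i(t)={}&g(X_i(\tau_i(t)))\mathbf 1_{\{\tau_i(t)>0\}}+h(X_i(0))\mathbf 1_{\{\tau_i(t)=0\}}\\
&+\int_{\tau_i(t)}^t\bar{\mathcal N}_\varepsilon\big(v^n(s,X_i(s))\big)ds+\int_{\mathbb T\times(\tau_i(t),t]}\rho_\varepsilon(X_i(s)-y)\,W(dy,ds),
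\end{aligned} \tag{2.7}
$$
where
$$
V^n(t)=\frac1n\sum_{i=1}^nA_i^n(t)\mathbf 1_D(X_i(t))\delta_{X_i(t)},\qquad v^n(t)=\mathbf 1_{\{t>\delta\}}P_\delta V^n(t-\delta).
$$
The delay $\delta$ makes this system explicit.

**Theorem 2.5.** Let $D$ be open and $h$ bounded. Take $\delta=\varepsilon^8$ and $n\ge\varepsilon^{-210}$. Then, for every $t>0$ and smooth $\varphi$, $\langle\varphi,V^n(t)\rangle\to\langle\varphi,u^D(t)\rangle$ in probability as $\varepsilon\to0$.

The exponent is crude. What matters is that it is finite, since Gronwall's inequality applied to (2.7) would require exponentially many particles.

Next we construct the $\Phi^4_3$ measure on $D$, in the sense of stochastic quantization.

**Theorem 2.6.** The laws $\Pi^D_t(h,\cdot)$ of $u^D(t)$, $t>0$, form a Feller transition function on $\mathcal E$. It has a unique invariant probability measure $\nu^D$. There are $C,c>0$ such that
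$$
\sup_D\ \sup_{h\in\mathcal E}\|\Pi^D_t(h,\cdot)-\nu^D\|_{TV}\le Ce^{-ct}.
$$

Finally, we describe which features of $D$ the solution sees. A point $x_0\in\partial D$ is *regular* if $\sigma^+=\inf\{s>0:B_s\notin D\}$ vanishes $\mathbb P_{x_0}$-almost surely. This is equivalent to Wiener's criterion.

**Theorem 2.7.**

a) Fix $h\in\mathcal E$. Almost surely, for every $D$, every regular $x_0\in\partial D$ and every $t\in(0,T]$,
$$
\lim_{D\ni x\to x_0}(u^D-\Psi^D)(t,x)=g(x_0). \tag{2.8}
$$
If $x_0$ is irregular, then for every sufficiently small $t$, (2.8) fails for at least one of the initial conditions $h$ and $h+1$.

b) Let $g=0$ and let $h$ be bounded. Suppose that $P_t^{D_n}\to S_t$ strongly in $L^2(\mathbb T)$ for each $t>0$. Let $u^S_\varepsilon$ solve (2.1) with $S$ in place of $P^D$. Then, for $t>0$ and smooth $\varphi$, the limits
$$
\lim_{n\to\infty}\langle\varphi,u^{D_n}(t)\rangle\quad\text{and}\quad\lim_{\varepsilon\to0}\langle\varphi,u^S_\varepsilon(t)\rangle
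$$
exist in probability and are equal.

**Remark 2.8.** Every sequence of open sets has a subsequence to which b) applies [DM87]. If $D_n\uparrow D$, the limit is $u^D$. If $D_n$ is obtained from $D$ by removing closed balls of radius $\mu/(4\pi n^3)$ centered on $n^{-1}\mathbb Z^3$, then $S_t=e^{-\mu t}P_t^D$ [CM97]. The limit is then the solution on $D$ with $m$ replaced by $m-\mu$.

We do not treat unbounded subsets of $\mathbb R^3$, and we do not compare $\nu^D$ with limits of lattice measures.

## 3 Estimates along the particle paths

The noise plays no part in Sections 3, 4 and 5.1. Let $J=[t_0,t_1]\subset[0,T]$, $\theta=t_1-t_0$ and $Q=(t_0,t_1]\times D$. When we work on $J$, the operators $P^D$, $\mathcal H$ and $G$ are started at $t_0$. **The constants implicit in $\lesssim$ never depend on $D$ or $J$.**

For $(t,x)\in Q$, let $\mathbf B_s=(t-s,B_s)$ under $\mathbb P_x$, and let $\zeta=\sigma\wedge(t-t_0)$. Then $GF(t,x)=\mathbb E_x\int_0^\zeta F(\mathbf B_s)ds$. We use the Kato norm (compare [AS82])
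$$
\|F\|_K=\sup_QG|F|\le\theta\|F\|_\infty .
$$
Integrating $G|F|(t_1,\cdot)$ over $D$ shows that convergence in this norm implies convergence in $L^1(J\times D')$ for $D'\Subset D$.

Let $\mathcal S$ be the space of bounded continuous $f$ on $Q$ for which $Lf$ is locally bounded and
$$
\|f\|_{\mathcal S}=\|f\|_\infty+\|Lf\|_K<\infty .
$$
Such functions are locally in $W^{1,2}_p$ for every finite $p$, so Itô's formula applies to them. If $\zeta_n\uparrow\zeta$ are the exit times of $\mathbf B$ from cylinders exhausting $Q$, then for $s\le\infty$,
$$
f(t,x)=\mathbb E_xf(\mathbf B_{s\wedge\zeta_n})+\mathbb E_x\int_0^{s\wedge\zeta_n}Lf(\mathbf B_r)\,dr. \tag{3.1}
$$

Say that $f\in\mathcal S$ has *boundary values* $(h,\gamma)$ if, from each starting point, $f(\mathbf B_{\zeta_n})$ converges almost surely to $h(B_\zeta)$ on $\{B_\zeta\in D\}$ and to $\gamma(\mathbf B_\zeta)$ otherwise. By (3.1) and martingale convergence, this holds if and only if
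$$
f=P^Dh+\mathcal H\gamma+GLf. \tag{3.2}
$$
The boundary values of a product are the products of the boundary values.

The test function in the next proof is borrowed from the theory of equations with measure data [BoG89].

**Lemma 3.1.** For $f,f'\in\mathcal S$,
$$
\|GLf\|_\infty\le2\|f\|_\infty,\qquad \big\||\nabla f|^2\big\|_K\le\|f\|_\infty\|f\|_{\mathcal S},\qquad\|ff'\|_{\mathcal S}\lesssim\|f\|_{\mathcal S}\|f'\|_{\mathcal S}, \tag{3.3}
$$
$$
\|\nabla f\|_K\lesssim\|f\|_K^{0.45}\,\|f\|_{\mathcal S}^{0.55}. \tag{3.4}
$$

*Proof.* The first bound follows from (3.1). Let $\phi$ be convex and $C^2$, with $\phi(0)=\phi'(0)=0$. Then $0\le\phi(r)\le r\phi'(r)$, and $L\phi(f)=\phi'(f)Lf-\phi''(f)|\nabla f|^2$. Applying (3.1) to $\phi(f)$ gives
$$
\big\|\phi''(f)|\nabla f|^2\big\|_K\le\|\phi'(f)\|_\infty\|f\|_{\mathcal S}. \tag{3.5}
$$
The choice $\phi(r)=r^2$ gives the second bound. The third follows from $L(ff')=fLf'+f'Lf-2\nabla f\cdot\nabla f'$ and the Cauchy–Schwarz inequality.

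For (3.4), assume $\|f\|_{\mathcal S}=1$. Put $\eta=\|f\|_K^{9/10}$ and take $\phi''(r)=(1+|r|/\eta)^{-10/9}$, so that $|\phi'|\le9\eta$. Since $|f|\le1$,
$$
\|1/\phi''(f)\|_K\lesssim1+\eta^{-10/9}\|f\|_K\lesssim1 .
$$
By Cauchy–Schwarz and (3.5), $\|\nabla f\|_K\lesssim\eta^{1/2}$. ∎

If $F$ is bounded on $J\times\mathbb T$, we can apply the first bound in (3.3) to $f(t)=\int_{t_0}^tP_{t-s}F(s)ds$. This gives
$$
\|GF\|_\infty\lesssim\|F\|_{-1}. \tag{3.6}
$$

The next lemma is our substitute for regularity of the boundary.

**Lemma 3.2.** Let $f\in\mathcal S$ be extended by zero off $Q$, and let $f^{(s)}(t)=P_sf(t-s)$. Then, on $Q$,
$$
|f-f^{(s)}|(t,x)\le2\|f\|_\infty\mathbb P_x(\zeta\le s)+\mathbb E_x\int_0^{s\wedge\zeta}|Lf|(\mathbf B_r)\,dr. \tag{3.7}
$$
Moreover $\|\mathbb P_\cdot(\zeta\le s)\|_K\le s$ and $\|f-f^{(s)}\|_K\le2s\|f\|_{\mathcal S}$.

*Proof.* We have $f^{(s)}(t,x)=\mathbb E_xf(\mathbf B_s)$, and $f(\mathbf B_s)=f(\mathbf B_{s\wedge\zeta_n})$ unless $\zeta_n\le s$. So (3.7) follows from (3.1) as $n\to\infty$. By the Markov property,
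$$
G\big[\mathbb P_\cdot(\zeta\le s)\big](t,x)=\mathbb E_x\int_0^\zeta\mathbf 1_{\{\zeta-r\le s\}}\,dr\le s .
$$
In the same way, $G$ applied to the last term in (3.7) equals
$$
\mathbb E_x\int_0^\zeta\int_r^{(r+s)\wedge\zeta}|Lf|(\mathbf B_{r'})\,dr'dr\le s\|Lf\|_K. \qquad\text{∎}
$$

We now define the solution space. It is an interpolation space in the sense of the real $J$-method [BL76], but no interpolation theory is needed.

**Definition 3.3.** Let $[F]=\|GF\|_\infty^{1/3}\|F\|_K^{2/3}$. The space $\mathcal Z=\mathcal Z(J)$ consists of the sums $z=\sum_iGF_i$ with each $F_i$ bounded and $\sum_i[F_i]<\infty$. The norm $\|z\|_{\mathcal Z}$ is the infimum of $\sum_i[F_i]$ over such representations.

Since $\|GF\|_\infty\le[F]\le\|F\|_K$, (3.3) gives
$$
\|z\|_\infty+\big\||\nabla z|^2\big\|_K^{1/2}\lesssim\|z\|_{\mathcal Z}. \tag{3.8}
$$
Absolutely convergent series converge in $\mathcal Z$, so it is a Banach space. If $F$ is a $K$-limit of bounded functions, it follows that $GF\in\mathcal Z$ and $\|GF\|_{\mathcal Z}\le[F]$. By truncation, this applies whenever $\|F^2\|_K<\infty$.

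The following two product estimates are the core of the paper.

**Lemma 3.4.** For $f\in\mathcal S$ and time-dependent distributions $b$ and $Z$ on $\mathbb T$,
$$
\sum_j\|G(\Delta_jb\cdot\nabla f)\|_{\mathcal Z}\lesssim\|b\|_{-\kappa}\,\|\nabla f\|_K^{2/3}\,\|f\|_{\mathcal S}^{1/3}, \tag{3.9}
$$
$$
\sum_j\|G(f\,\Delta_jZ)\|_{\mathcal Z}\lesssim\|Z\|_{-\alpha}\,\|f\|_K^{2/3}\,\|f\|_{\mathcal S}^{1/3}. \tag{3.10}
$$

*Proof.* Assume $\|f\|_{\mathcal S}=\|b\|_{-\kappa}=\|Z\|_{-\alpha}=1$.

For $\lambda\ge1$, define $f_\lambda=\int_0^\infty\lambda e^{-\lambda s}f^{(s)}ds$ on $J\times\mathbb T$. Lemma 3.2 gives $\|f-f_\lambda\|_K\le2/\lambda$. Since $Lf_\lambda=\lambda(f-f_\lambda)$, we also have $\|f-f_\lambda\|_{\mathcal S}\le4$. Hence (3.4) and the smoothing of the heat semigroup give, respectively,
$$
\|\nabla(f-f_\lambda)\|_K\lesssim\lambda^{-1/4},\qquad\|\nabla f_\lambda\|_{1/2}\lesssim\lambda^{3/4}.
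$$
Split $\nabla f$ into these two parts, and use (3.6) on the second:
$$
\begin{aligned}
\|G(\Delta_jb\cdot\nabla f)\|_\infty&\lesssim\|\Delta_jb\|_\infty\lambda^{-1/4}+\|\Delta_jb\|_{-2/5}\lambda^{3/4}\\
&\lesssim2^{\kappa j}\big(\lambda^{-1/4}+2^{-2j/5}\lambda^{3/4}\big).
\end{aligned}
$$
With $\lambda=2^{2j/5}$, this is $\lesssim2^{(\kappa-1/10)j}$. Also $\|\Delta_jb\cdot\nabla f\|_K\le2^{\kappa j}\|\nabla f\|_K$. Therefore
$$
[\Delta_jb\cdot\nabla f]\lesssim2^{(\kappa-1/30)j}\|\nabla f\|_K^{2/3},
$$
and (3.9) follows because $\kappa<1/30$.

For (3.10), put $A=\|f\|_K\le T$. The indices with $4^jA\le1$ contribute at most $\sum2^{\alpha j}A\lesssim A^{1-\alpha/2}$. For the other indices we use a corrector, as in Zvonkin's method. Let $U_j(t)=\int_{t_0}^tP_{t-s}\Delta_jZ(s)ds$. Then
$$
\|U_j\|_\infty\lesssim2^{(\alpha-2)j},\qquad\|\nabla U_j\|_\infty\lesssim2^{(\alpha-1)j}.
$$
Write $f\Delta_jZ=F_j'+F_j''$, where
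$$
F_j'=L(U_jf)-U_jLf,\qquad F_j''=2\nabla U_j\cdot\nabla f.
$$
The squares of both terms have finite $K$-norm. By Lemma 3.1,
$$
\|F_j''\|_K\lesssim2^{(\alpha-1)j}A^{0.45},\qquad\|GF_j'\|_\infty\lesssim2^{(\alpha-2)j},\qquad\|F_j'\|_K\le2^{\alpha j}A+\|F_j''\|_K .
$$
Young's inequality now gives
$$
[F_j']+[F_j'']\lesssim2^{(\alpha-2/3)j}A^{2/3}+2^{(\alpha-2)j}+2^{(\alpha-1)j}A^{0.45}.
$$
The sum over $4^jA>1$ is $\lesssim A^{2/3}+A^{0.745}+A^{0.695}\lesssim A^{2/3}$. ∎

## 4 Boundary behavior

The transformed equation has the singular data (2.3). We show here that their caloric extension is a sum of boundary layers, which are large in the supremum norm and small in the Kato norm. Take $J=[0,T]$.

**Definition 4.1.** The space $\mathcal B$ consists of the sums $H=\sum_{k\ge0}H_k$ of caloric functions on $Q$ with
$$
\|H_k\|_\infty\le c\,2^{0.26k},\qquad\|H_k\|_K\le c\,2^{-0.73k}.
$$
The norm $\|H\|_{\mathcal B}$ is the infimum of the possible $c$.

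This is a Banach space. Since its elements are caloric, convergence in $\mathcal B$ implies local uniform convergence in $Q$. For $c=1$, on any subinterval of length $\theta$,
$$
\|H_k\|_K\le\theta^r2^{(0.99r-0.73)k}\quad(0\le r\le1),\qquad\|\nabla H_k\|_K\lesssim2^{-0.18k}. \tag{4.1}
$$
The first bound interpolates with $\|H_k\|_K\le\theta\|H_k\|_\infty$, and the second is (3.4).

For functions on $[0,T]\times\mathbb T$, let
$$
|\gamma|_*=\sup_x\ \sup_{s<t}\ (t-s)^{-0.74}\Big|\int_s^t\gamma(r,x)\,dr\Big| .
$$
Let $|f|_{\rm par}$ be the Hölder norm with exponent $0.45$ in time and $0.9$ in space.

**Lemma 4.2.** Let $h$ be bounded on $\mathbb T$, and let $\gamma$ be bounded and continuous on $(0,T]\times\mathbb T$. Then

a) $\|\mathcal H\gamma\|_{\mathcal B}\lesssim|\gamma|_*$;

b) $\|P^Dh\|_{\mathcal B}+\sup_{t\le T}t^{1/3}\|P_t^Dh\|_\infty\lesssim\|h\|_{-\alpha}$;

c) $|f\gamma|_*+\|f\mathcal H\gamma-\mathcal H(f\gamma)\|_\infty\lesssim|f|_{\rm par}|\gamma|_*$.

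*Proof.* We normalize the norms on the right to be one.

a) Extend $\gamma$ by zero to negative times, and let $n=99$. Choose $\varphi_0\in C_c^\infty(0,1)$ with integral one and with vanishing moments of orders $1,\dots,n$. For $k\ge1$, let $\varphi_k=2^k\varphi_0(2^k\cdot)-2^{k-1}\varphi_0(2^{k-1}\cdot)$. With convolution in time, set
$$
\gamma_k=\varphi_k*\gamma,\qquad H_k=\mathcal H\gamma_k .
$$
The partial sums of $\sum\gamma_k$ converge boundedly to $\gamma$ for $t>0$, so $\sum H_k=\mathcal H\gamma$.

For any fixed $\chi\in C_c^\infty(0,1)$, one integration by parts gives $\|2^k\chi(2^k\cdot)*\gamma\|_\infty\lesssim2^{0.26k}$. In particular $\|H_k\|_\infty\le\|\gamma_k\|_\infty\lesssim2^{0.26k}$.

By the moment conditions, $\varphi_1$ is the $n$th derivative of a function in $C_c^\infty(0,1)$. Also, $\mathcal H$ commutes with these convolutions, because $D$ does not depend on time. Hence for $k\ge1$,
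$$
H_k=\partial_t^n\tilde H_k\ \text{ on }(-\infty,T]\times D,\qquad\|\tilde H_k\|_\infty\lesssim2^{(0.26-n)k},
$$
and both functions vanish for $t\le0$.

Let $\eta\le1$, and let $\chi_\eta$ be a rescaled smooth probability density supported in $(\eta/2,\eta)$. We have $\|\partial_s^iP_s\|_{L^\infty\to L^\infty}\lesssim s^{-i}$, so $n$ integrations by parts give
$$
\Big\|\int\chi_\eta(s)P_sH_k(t-s)\,ds\Big\|_\infty\lesssim\eta^{-n}\|\tilde H_k\|_\infty .
$$
Averaging (3.7) against $\chi_\eta$, we obtain
$$
|H_k(t,x)|\lesssim2^{0.26k}\big((2^k\eta)^{-n}+\mathbb P_x(\zeta\le\eta)\big).
$$
Take $\eta=2^{-0.99k}$, so that $(2^k\eta)^{-n}=\eta$. Lemma 3.2 gives $\|H_k\|_K\lesssim2^{-0.73k}$.

b) The strong Markov property gives $P^D_th=P_th-\mathcal H(P_\cdot h)(t)$. Since $\|P_sh\|_\infty\lesssim s^{-0.255}$, we have $|P_\cdot h|_*\lesssim1$, and a) applies to the second term. For the first, write $P_th=\sum_jP_t\Delta_jh$. With $k=2j$, the $j$th summand has supremum norm $\lesssim2^{0.255k}$. Its Kato norm is at most $\int_0^T\|P_s\Delta_jh\|_\infty ds\lesssim2^{-0.745k}$. This proves the bound in $\mathcal B$.

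Finally, $tP_t^Dh=G(P^Dh)(t)$. Apply (4.1) on $[0,t]$ with $r=2/3$ to get $t\|P^D_th\|_\infty\lesssim t^{2/3}$.

c) The bound on $|f\gamma|_*$ is the estimate for Young integrals, since $0.45+0.74>1$. For the commutator, extend $f$ constantly in time outside $[0,T]$. Let $f_k$ be its mollification at scale $2^{-k}$ in time and $2^{-k/2}$ in space. Then
$$
\|f-f_k\|_\infty\lesssim2^{-0.45k},\qquad\|\nabla f_k\|_\infty\lesssim2^{0.05k},\qquad\|Lf_k\|_\infty\lesssim2^{0.55k}.
$$
The commutator equals $\sum_k(fH_k-\mathcal H(f\gamma_k))$. Replacing $f$ by $f_k$ in the $k$th term costs $O(2^{-0.19k})$. The function $f_kH_k$ has boundary values $(0,f_k\gamma_k)$, so (3.2) gives
$$
f_kH_k-\mathcal H(f_k\gamma_k)=G\big(H_kLf_k-2\nabla f_k\cdot\nabla H_k\big).
$$
By (4.1), this is $O(2^{-0.18k}+2^{-0.13k})$. All these bounds are summable. ∎

## 5 Existence and uniqueness of the weighted particle system

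### 5.1 The transformed equation

Consider deterministic data $\mathbf d=(a,b,Z_0,Z_1,Z_2,H)$ with $\|Z_0\|_{-\alpha}<\infty$, and set
$$
\|\mathbf d\|=\|a\|_\infty+\|b\|_{-\kappa}+\|Z_1\|_{-\alpha}+\|Z_2\|_{-\alpha}+\|GZ_0\|_{\mathcal Z([0,T])}+\|H\|_{\mathcal B}.
$$
Here $GZ_0=\sum_jG\Delta_jZ_0$. By (3.10) with $f=1$, its norm is $\lesssim\|Z_0\|_{-\alpha}$.

We will pass between $[0,T]$ and subintervals $J$. The map $z\mapsto z-P^D_{\cdot-t_0}z(t_0)$ sends $\mathcal Z([0,T])$ to $\mathcal Z(J)$ with norm at most $2$. Conversely, an element of $\mathcal Z(J)$, extended by zero before $t_0$ and by the flow $P^D$ after $t_1$, belongs to $\mathcal Z([0,T])$. Both facts follow by replacing $F_i$ with $\mathbf 1_JF_i$ in Definition 3.3.

On $J$, let $\|y\|_{\mathcal Y}$ be the infimum of $\sum_i\|f_i\|_\infty^{1/3}\|f_i\|_{\mathcal S}^{2/3}$ over representations $y=\sum_if_i$ with $f_i\in\mathcal S$. Then $\|z\|_{\mathcal Y}\le2\|z\|_{\mathcal Z}$, and $\|y\|_{\mathcal Y}=\|y\|_\infty$ for bounded caloric $y$.

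**Lemma 5.1.** If $\|y\|_{\mathcal Y}<\infty$, the limit
$$
\Phi(H+y)=\lim_{j\to\infty}GF_j(H+y)
$$
exists in $\mathcal Z(J)$. Expand it into terms that are multilinear in the data and in $y$. A term with $n$ factors of type $y$, evaluated at $y_1,\dots,y_n$, has norm
$$
\lesssim\theta^{n/3}\prod_{i=1}^n\|y_i\|_{\mathcal Y}
$$
times the product of the norms of the data occurring in it.

*Proof.* The term $GZ_0$ has already been treated. For the others, it suffices to prove summable bounds when each $H$ is replaced by a layer and each $y_i$ by a single function $f,f',f''\in\mathcal S$. Normalize the data, and normalize these functions by $\|f\|_\infty^{1/3}\|f\|_{\mathcal S}^{2/3}=1$. Then
$$
\|f\|_\infty\le\|f\|_\infty^{2/3}\|f\|_{\mathcal S}^{1/3}\le1 .
$$
Let $k$ be the largest layer index in the term.

Use (3.9) for the terms containing $b$, and (3.10) for those containing $Z_1$ or $Z_2$. For the terms containing $a$, use $\|GF\|_{\mathcal Z}\le\|F\|_K$. Products are bounded in $\mathcal S$ by (3.3). In the Kato norm, we apply (4.1) to $H_k$ with the value of $r$ shown below, and bound the other factors by their supremum norms.

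| Term | $r$ | Bound |
|---|---|---|
| $b\cdot\nabla H_k$ | – | $2^{(-0.36+0.26)k/3}$ |
| $Z_1H_k$, $\ Z_2H_kH_l$ | $0$ | $2^{(-0.94+0.52)k/3}$ |
| $aH_kH_lH_{l'}$ | $0$ | $2^{-0.21k}$ |
| $Z_2H_kf$ | $1/2$ | $\theta^{1/3}2^{(-0.47+0.26)k/3}$ |
| $aH_kH_lf$ | $1/3$ | $\theta^{1/3}2^{-0.14k}$ |
| $aH_kff'$ | $2/3$ | $\theta^{2/3}2^{-0.07k}$ |
| $b\cdot\nabla f$ | – | $\theta^{1/3}$ |
| $Z_1f$, $\ Z_2ff'$ | – | $\theta^{2/3}$ |
| $aff'f''$ | – | $\theta$ |

For $b\cdot\nabla f$ we used $\|\nabla f\|_K\le(\theta\|f\|_\infty\|f\|_{\mathcal S})^{1/2}$, which follows from (3.3). The smaller layer indices contribute at most a factor $(k+1)^2$, so all the series converge absolutely. ∎

Note that $\Phi(v)$ depends only on $v$, and not on how $v$ is split into $H$ and $y$. If the coefficients are bounded functions, dominated convergence gives $\Phi(v)=GF(v)$.

**Proposition 5.2.** Suppose $\|\mathbf d\|\le M$ and $a\ge1/M$, and let $y_0$ be bounded. There is a unique $z\in\mathcal Z([0,T])$ such that
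$$
z=\Phi(H+y),\qquad y=P^Dy_0+z. \tag{5.1}
$$
It satisfies
$$
\|y(t)\|_\infty\lesssim\min\{t^{-1/2},\,1+\|y_0\|_\infty\}. \tag{5.2}
$$
For two such sets of data with $\|y_0\|_\infty,\|y_0'\|_\infty\le M$,
$$
\|y-y'\|_\infty\lesssim\|\mathbf d-\mathbf d'\|+\|y_0-y_0'\|_\infty. \tag{5.3}
$$
The constants depend only on $M$ and $T$. The same statements hold with any other initial time.

*Proof.* By the remarks on subintervals, (5.1) is equivalent to the corresponding equations on the successive intervals of any finite partition.

Consider an interval $J$ with $\|y(t_0)\|_\infty\le N$ and $\theta\le cN^{-2}$, where $c\le1\le N$. Write
$$
\Phi(H+y)=-G(ay^3)+\mathcal R(y).
$$
On the ball $\|z\|_{\mathcal Z(J)}\le N$, Lemma 5.1 shows that the cubic term has norm $\lesssim cN$ and Lipschitz constant $\lesssim c$. It also gives
$$
\|\mathcal R(y)\|_{\mathcal Z}\lesssim1+\theta^{1/3}N+\theta^{2/3}N^2\lesssim N^{2/3},\qquad
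\operatorname{Lip}\mathcal R\lesssim\theta^{1/3}+\theta^{2/3}N\lesssim N^{-1/3}.
$$
Fix $c$ small and then $N_0$ large. For $N\ge N_0$, the fixed point map preserves the ball and contracts by a factor $1/2$. Its fixed point satisfies $\|y\|_\infty\le2N$. Any two solutions on $[0,T]$ lie in all these balls once $N$ is large enough, which proves uniqueness.

Let $\bar y$ be the fixed point on $J$ with $\mathcal R$ omitted. The contraction property gives $\|y-\bar y\|_\infty\lesssim N^{2/3}$. Now $\bar y\in\mathcal S$ solves $L\bar y=-a\bar y^3$ with boundary values $(y(t_0),0)$. Let
$$
\beta(t)=\big(N^{-2}+2(t-t_0)/M\big)^{-1/2},
$$
so that $L\beta\ge-a\beta^3$. Each of the functions $f=\beta\pm\bar y$ has nonnegative boundary values and satisfies $Lf\ge-Vf$ for some bounded $V$. The Feynman–Kac formula therefore gives $|\bar y|\le\beta$. When $\theta=cN^{-2}$, we conclude that
$$
\|y(t_1)\|_\infty\le(1+2c/M)^{-1/2}N+O(N^{2/3})\le qN
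$$
for a fixed $q<1$, after increasing $N_0$.

Iterate with $N_i=\max\{q^i\|y_0\|_\infty,N_0\}$ and steps of length $cN_i^{-2}$. Finitely many steps cover $[0,T]$, and $\|y\|_\infty\le2N_i$ during step $i$. As long as $N_i>N_0$, that step ends at time
$$
\sum_{l\le i}cN_l^{-2}\lesssim N_i^{-2}.
$$
This proves existence and (5.2).

For (5.3), use a common partition with $N=M\vee N_0$. On each interval, multilinearity gives
$$
\|z-z'\|_{\mathcal Z(J)}\le\tfrac12\|z-z'\|_{\mathcal Z(J)}+C\big(\|\mathbf d-\mathbf d'\|+\|y(t_0)-y'(t_0)\|_\infty\big).
$$
The number of intervals depends only on $M$ and $T$. ∎

### 5.2 Proof of Theorem 2.2

Let $\mathbb X_\varepsilon=(\Xi_\varepsilon,Y_\varepsilon,R_\varepsilon,Z_{0,\varepsilon},Z_{1,\varepsilon},Z_{2,\varepsilon})$. Equip it with the norms of Proposition 2.3 b) together with $|\Xi_\varepsilon|_*$. By that proposition and Lemma A.1, $\mathbb X_\varepsilon$ converges in probability to a limit $\mathbb X$. Its norm also controls $|Y_\varepsilon|_{\rm par}$, because
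$$
\|\Delta_j(Y_\varepsilon(t)-Y_\varepsilon(s))\|_\infty\lesssim\|\mathbb X_\varepsilon\|\,2^{-(1-\kappa)j}\min\{1,4^j|t-s|\}.
$$

Fix $\varepsilon>0$ and omit it from the notation. Define $v_0$ and $\gamma$ by (2.3), using the mollified objects. By (2.1) and (2.2), $u-\Xi$ belongs to $\mathcal S$ and has boundary values $(h-\Xi(0),\,g-\Xi)$. Since $\mathcal S$ is an algebra, $v=e^{3Y}(u-\Xi-R)$ belongs to $\mathcal S$ and has boundary values $(v_0,\gamma)$. Proposition 2.3 gives $Lv=F(v)$, and $\|F(v)^2\|_K<\infty$ by (3.3). Thus (3.2) becomes
$$
v=P^Dv_0+\mathcal H\gamma+z,\qquad z=\Phi(v)\in\mathcal Z. \tag{5.4}
$$
Subtracting (2.2) from $u=\Xi+R+e^{-3Y}v$, we find
$$
\begin{aligned}
w={}&R+P^D\Xi(0)-G\Xi+e^{-3Y}\mathcal H\big(e^{3Y}(g-R)\big)\\
&+e^{-3Y}\big[e^{3Y}\mathcal H\Xi-\mathcal H(e^{3Y}\Xi)\big]+e^{-3Y}(P^Dv_0+z).
\end{aligned} \tag{5.5}
$$
Consider the terms other than the last one, in the norm $\sup_tt^{1/3}\|\cdot\|_\infty$. By (3.6) and Lemma 4.2, they are bounded and Lipschitz functions of $\mathbb X_\varepsilon$ on bounded sets, uniformly in $D$.

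For a), apply Proposition 5.2 with $H=\mathcal H\gamma$ and $y_0=v_0$. By Lemma 4.2, $M$ can be chosen as a function of $\|\mathbb X_\varepsilon\|$ and $\|g\|_\infty$ alone. Then (5.2) bounds the last term of (5.5), independently of $h$ and $D$.

For b), apply it instead with $H=\mathcal H\gamma+P^Dv_0$ and $y_0=0$. By Lemma 4.2, the data $\mathbf d$ are Lipschitz functions of $(\mathbb X_\varepsilon,h)$ on bounded sets, with $h$ measured in $\mathcal E$. By (5.3), so is $z$. Lemma 4.2 b) handles the term $P^Dv_0$. Again no constant depends on $D$.

The data $\mathbf d$ and the explicit terms of (5.5) extend by continuity to $(\mathbb X,h)$ for $h\in\mathcal E$. For these limiting data, define $z$ by Proposition 5.2 and $w^D$ by (5.5). Whenever $\mathbb X_\varepsilon$, $\mathbb X$, $h_\varepsilon$ and $h$ have norms at most $M$,
$$
\sup_D\ \sup_{t\le T}t^{1/3}\|w_\varepsilon^D(t)-w^D(t)\|_\infty\le C(M)\big(\|\mathbb X_\varepsilon-\mathbb X\|+\|h_\varepsilon-h\|_{-\alpha}\big).
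$$
The same estimates give the Lipschitz dependence on $h$. ∎

**Remark 5.3.** Adding a bounded forcing $\psi$ to the mollified equation replaces $Z_0$ by $Z_0+e^{3Y}\psi$. On $\{\|\mathbb X_\varepsilon\|\le M\}$, this changes $\mathbf d$ by
$$
\|G(e^{3Y}\psi)\|_{\mathcal Z}\le C(M)\min\{\|\psi\|_K,\|\psi\|_{-\alpha}\}.
$$
So (5.3) controls the effect of the forcing, uniformly in $\varepsilon$ and $D$.

### 5.3 Proof of Theorem 2.4

Given $W$ and $X_i(t)=x\in D$, the path $s\mapsto X_i(t-s)$ is a Brownian motion started at $x$. For this path, $\zeta=t-\tau_i(t)$. Given $W$, the particles are independent and identically distributed.

By Lemma 4.2 c), the mollified functions $\Gamma_\varepsilon$ converge uniformly in probability. Their limit is the function $\Gamma$ of (2.3), which is therefore continuous. Since $\Gamma(0)=0$, the conditional mean of $A_i^\partial(t)$ is $\mathcal H\Gamma(t,x)$. By the law of large numbers, these weights represent $k=\mathcal H\Gamma$.

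For $\varepsilon>0$, we have
$$
\mathcal H\gamma+P^Dv_0=P_tv_0+\partial_t\mathcal H\Gamma_\varepsilon .
$$
Passing to the limit shows that $P_tv_0+\partial_tk$ is the element $H\in\mathcal B$ used in the proof of Theorem 2.2 b).

For bounded $F$, Itô's formula gives
$$
\int_0^\zeta F(\mathbf B_s)\,ds=GF(t,x)+\int_0^\zeta\nabla GF(\mathbf B_s)\cdot dB_s .
$$
By (3.8), this identity extends to $K$-limits of bounded functions. For such $F$, the left side has mean $GF(t,x)$ and $L^2(\mathbb P_x)$ norm $\lesssim\|GF\|_{\mathcal Z}$.

Let $z\in\mathcal Z$. Each $F_j(H+z)$ is a $K$-limit of bounded functions, and $GF_j(H+z)$ converges in $\mathcal Z$ by Lemma 5.1. Hence the limit in (2.5) exists in $L^2$ conditionally on $W$, and
$$
\mathbb E[A_i(t)\mid W,X_i(t)]=\Phi(H+z)(t,X_i(t)).
$$
The weights therefore represent $\Phi(H+z)$. They represent $z$ if and only if $z=\Phi(H+z)$, and Proposition 5.2 gives exactly one solution. The formula for $u^D$ follows by letting $\varepsilon\to0$ in (5.4), where the convergence is locally uniform in $(0,T]\times D$. ∎

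## 6 Finite systems, equilibrium and dependence on the domain

### 6.1 Proof of Theorem 2.5

The function $\bar{\mathcal N}=\bar{\mathcal N}_\varepsilon$ is $O(\varepsilon^{-3})$ and has Lipschitz constant $O(\varepsilon^{-2})$. Put $F=\bar{\mathcal N}(v^n)$ and
$$
U=P^Dh+\mathcal Hg+\Psi^D_\varepsilon+GF .
$$
We first show that for bounded deterministic $\varphi$ and $t\le T$,
$$
\mathbb E|\langle\varphi,V^n(t)-U(t)\rangle|\lesssim\|\varphi\|_\infty\,\varepsilon^{-5}\delta^{-2}n^{-1/5}. \tag{6.1}
$$

Assume $\|\varphi\|_\infty=1$. Given $W$, the contributions of $g$, $h$ and $W$ to (2.7) are independent for different $i$. Their conditional means, after testing, are the corresponding terms of $\langle\varphi,U(t)\rangle$. Their second moments are $O(\varepsilon^{-3})$, so they contribute an error $O(\varepsilon^{-3/2}n^{-1/2})$.

The remaining part of $\langle\varphi,V^n(t)\rangle$ is
$$
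\int_0^t\frac1n\sum_iF(s,X_i(s))\,\varphi(X_i(t))\,\mathbf 1_{\{X_i([s,t])\subset D\}}\,ds .
$$
Fix $s$, and condition on $W$ and on all paths up to time $s$. The summands are then independent, with means $F(s,X_i(s))\phi(X_i(s))$, where $\phi=P^D_{t-s}\varphi$. Replacing them by their means costs $O(\varepsilon^{-3}n^{-1/2})$.

It remains to test $F(s)$ against $\nu=\frac1n\sum_i\phi(X_i(s))\delta_{X_i(s)}-\phi\,dx$. Partition $\mathbb T$ into cubes $I$ of side $\ell\approx n^{-1/5}$. The $X_i(s)$ are independent and uniform, so $\mathbb E|\nu(I)|\le\ell^{3/2}n^{-1/2}$. Freezing $F(s)$ on each cube gives
$$
\mathbb E|\langle F(s),\nu\rangle|\lesssim\varepsilon^{-3}\ell^{-3/2}n^{-1/2}+\ell\,\mathbb E\operatorname{Lip}F(s).
$$
We have $\mathbb E|A_i^n(s)|\lesssim\varepsilon^{-3}$, and the gradient of the kernel of $P_\delta$ is $O(\delta^{-2})$. Hence $\mathbb E\operatorname{Lip}F(s)\lesssim\varepsilon^{-5}\delta^{-2}$, and (6.1) follows.

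Next we show that $\psi=\bar{\mathcal N}(v^n)-\bar{\mathcal N}(U)$ satisfies $\|\psi\|_K\to0$ in probability. We compare both terms with $\bar{\mathcal N}(U^{(\delta)})$, in the notation of Lemma 3.2. The heat kernel belongs to $L^{3/2}([0,T]\times\mathbb T)$, so $\|\cdot\|_K\lesssim\|\cdot\|_{L^3}$. Apply (6.1) to the kernel of $P_\delta$, which is $O(\delta^{-3/2})$. This gives
$$
\mathbb E\big\|\bar{\mathcal N}(v^n)-\bar{\mathcal N}(U^{(\delta)})\big\|_K^3\lesssim\varepsilon^{-6}\cdot\varepsilon^{-2}\cdot\varepsilon^{-5}\delta^{-7/2}n^{-1/5}\le\varepsilon .
$$

Write $O_P$ for bounds in probability. We have $\|\Xi_\varepsilon\|_\infty\lesssim\varepsilon^{-\alpha}\|\Xi\|_{-\alpha}$, so (2.2) gives $\|U-\Xi_\varepsilon\|_{\mathcal S}=O_P(\varepsilon^{-3})$. Lemma 3.2 applies to this part of $U$. For the remaining part $f=\mathbf 1_Q\Xi_\varepsilon$,
$$
|f-f^{(\delta)}|(t,x)\le2\|\Xi_\varepsilon\|_\infty\mathbb P_x(\zeta\le\delta)+\mathbb E_x|\Xi_\varepsilon(t,x)-\Xi_\varepsilon(\mathbf B_\delta)| .
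$$
By (A.1), the last term is $O_P(\varepsilon^{-3/2}\delta^{1/2})$ in $L^3$. Altogether,
$$
\big\|\bar{\mathcal N}(U^{(\delta)})-\bar{\mathcal N}(U)\big\|_K=O_P\big(\varepsilon^{-5}\delta+\varepsilon^{-7/2}\delta^{1/2}\big)=O_P(\varepsilon^{1/2}).
$$
This proves the claim about $\psi$.

Let $\tilde u$ solve (2.1) with the additional forcing $\psi$. By Remark 5.3, $\|\tilde u-u^D_\varepsilon\|_\infty\to0$ in probability. The function $z$ in (5.4) is $O_P(1)$, so $\|u_\varepsilon^D\|_\infty=O_P(\varepsilon^{-\alpha})$. Thus $|\tilde u|\le\varepsilon^{-1}$ with probability tending to one. On that event, $\tilde u$ and $U$ solve the same equation, with the Lipschitz nonlinearity $\bar{\mathcal N}$ and the forcing $\psi$. So they coincide. The theorem now follows from (6.1), Theorem 2.2 and Lemma A.2. ∎

### 6.2 Proof of Theorem 2.6

Ergodicity on the torus has been obtained from strong Feller and support theorems; see [HM18, HS22], and [TW18] for two dimensions. We also shift the noise, as in [HM18], but use the shift to couple two solutions directly.

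For $\varepsilon>0$, (2.1) defines a Markov process with a transition function $\Pi^\varepsilon_t$. Let $\Lambda$ be bounded and continuous on $\mathcal E$. By Theorem 2.2 and Lemma A.2, $\Pi^D_t\Lambda$ is continuous, and $\Pi^\varepsilon_t\Lambda(h_\varepsilon)\to\Pi^D_t\Lambda(h)$ whenever $h_\varepsilon\to h$. Since $u^D_\varepsilon(t)\to u^D(t)$ in $\mathcal E$ in probability, the Chapman–Kolmogorov equations pass to the limit.

Take $T=2$. Choose $M$ so that $\Omega_\varepsilon=\{\|\mathbb X_\varepsilon\|\le M\}$ has probability at least $3/4$ for all small $\varepsilon$. Let $u$ and $u'$ solve (2.1) with bounded initial conditions $h$ and $h'$. For $r\in[0,1]$, let $u^r$ solve the same equation on $[1,2]$, started from
$$
u^r(1)=ru(1)+(1-r)u'(1).
$$
By the implicit function theorem, $r\mapsto u^r$ is $C^1$ in the supremum norm.

On $\Omega_\varepsilon$, apply Proposition 5.2 with $H=\mathcal H\gamma$. By (5.2), the functions $y^r(1)$ corresponding to $u^r(1)$ are bounded independently of $h$ and $h'$. Then (5.3) on $[1,2]$ gives $|\partial_ru^r|\le C_1$. The constant $C_1$ does not depend on $\varepsilon$, $D$, $h$ or $h'$.

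For $t\le1$, set $\tilde u(t)=u'(t)$ and $\psi(t)=0$. For $1<t\le2$, set
$$
\tilde u(t)=u^{t-1}(t),\qquad\psi(t)=\partial_ru^r(t)\big|_{r=t-1}.
$$
Both processes are adapted to $W$, and $\tilde u(2)=u(2)$. For $r\le t-1$,
$$
\partial_ru^r(t)=P^D_{t-1-r}\psi(1+r)+\int_{1+r}^tP^D_{t-s}\,\partial_r\mathcal N_\varepsilon(u^r(s))\,ds .
$$
Integration over $r\in[0,t-1]$ gives
$$
\tilde u(t)-u'(t)=\int_1^tP^D_{t-s}\big[\psi+\mathcal N_\varepsilon(\tilde u)-\mathcal N_\varepsilon(u')\big](s)\,ds .
$$
So $\tilde u$ solves (2.1) from $h'$ with the additional forcing $\psi$.

Let $\bar\psi=(\psi\wedge C_1)\vee(-C_1)$. Let $\hat u$ be the solution from $h'$ driven by $W+\bar\psi\,dx\,dt$; its additional forcing is $\rho_\varepsilon*\bar\psi$. On $\Omega_\varepsilon$ we have $\bar\psi=\psi$ and $\|\rho_\varepsilon*\psi-\psi\|_{-\alpha}\lesssim\varepsilon^\alpha$. By Remark 5.3 on $[1,2]$,
$$
\|\hat u(2)-u(2)\|_\infty\lesssim\varepsilon^\alpha\quad\text{on }\Omega_\varepsilon .
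$$

Let $\Lambda:\mathcal E\to[0,1]$ be Lipschitz. Girsanov's theorem and the Cauchy–Schwarz inequality give
$$
\mathbb E\Lambda(\hat u(2))\le C_2\big(\Pi_2^\varepsilon\Lambda(h')\big)^{1/2},\qquad C_2=e^{C_1^2/2}.
$$
Letting $\varepsilon\to0$, we obtain
$$
\Pi^D_2\Lambda(h)\le\tfrac14+C_2\big(\Pi^D_2\Lambda(h')\big)^{1/2}. \tag{6.2}
$$
This extends to all $h,h'\in\mathcal E$ by continuity, and then to indicators of Borel sets by approximation.

Put $c_0=(4C_2)^{-2}$. If $\Pi_2^D(h',A)\le c_0$, then (6.2) gives $\Pi^D_2(h,A)\le1/2$. So in every case
$$
\Pi^D_2(h,A)-\Pi^D_2(h',A)\le1-c_0 .
$$
Thus $\Pi_2^D$ contracts total variation distances by the factor $1-c_0$, and it has a unique fixed point $\nu^D$. For each $t$, $\nu^D\Pi_t^D$ is also a fixed point, so $\nu^D$ is invariant. The exponential bound follows because $c_0$ does not depend on $D$. ∎

### 6.3 Proof of Theorem 2.7

a) Let $x_0$ be regular. Then $\mathbb P_x(\sigma>s)\to0$ as $x\to x_0$, for every $s>0$. By (2.1), $w_\varepsilon^D(t,x)\to g(x_0)$. Along a subsequence, the convergence in Theorem 2.2 b) holds almost surely, and (2.8) follows.

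Now let $x_0$ be irregular, so that $\sigma^+>0$ almost surely under $\mathbb P_{x_0}$. The Markov property at a time $s\downarrow0$ gives
$$
\limsup_{D\ni x\to x_0}\mathbb P_x(\sigma>t)\ge\mathbb P_{x_0}(\sigma^+>2t),
$$
and the right side tends to one as $t\to0$. Let $w$ and $w'$ correspond to $h$ and $h+1$. By (5.5),
$$
w'-w=e^{-3Y}\big(P^De^{3Y(0)}+z'-z\big),\qquad z'-z=\Phi\big(H+P^De^{3Y(0)}+z'\big)-\Phi(H+z).
$$
In the last difference, the terms without a factor of type $y$ cancel. Lemma 5.1 on $[0,t]$ therefore gives $\|z'(t)-z(t)\|_\infty\le Ct^{1/3}$. Hence
$$
(w'-w)(t,x)\ge c\,\mathbb P_x(\sigma>t)-Ct^{1/3}
$$
with random constants $c,C>0$. For small $t$, the functions $w(t)$ and $w'(t)$ cannot both tend to $g(x_0)$.

b) Fix $\varepsilon$. Convolution with $\rho_\varepsilon$ is a Hilbert–Schmidt operator, so $\Psi_\varepsilon^{D_n}\to\Psi^S_\varepsilon$ in $L^2(\Omega\times[0,T]\times\mathbb T)$. By (2.2), these fields are almost surely bounded uniformly in $n$. Since $\mathcal N_\varepsilon'$ is bounded above and the semigroups are sub-Markovian, the same holds for $u_\varepsilon^{D_n}$ and $u^S_\varepsilon$. Gronwall's inequality then shows that $w_\varepsilon^{D_n}(t)\to w^S_\varepsilon(t)$ in $L^2(\mathbb T)$, in probability.

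By Theorem 2.2 b), $w^{D_n}_\varepsilon(t)\to w^{D_n}(t)$ uniformly in $n$ as $\varepsilon\to0$. So both iterated limits exist and agree. For the Gaussian parts, the Itô isometry shows that both iterated limits equal $\int_{\mathbb T\times[0,t]}S_{t-s}\varphi(y)\,W(dy,ds)$. ∎

## A Appendix

### A.1 Time integrals of the stationary Gaussian field

The Fourier coefficients $\hat\Xi_k$, $k\in\mathbb Z^3$, are orthogonal stationary Ornstein–Uhlenbeck processes, with rates $\mu_k=1+4\pi^2|k|^2$ and variances $1/(2\mu_k)$. Those of $\Xi_\varepsilon$ are $\hat\rho(\varepsilon k)\hat\Xi_k$. Since $\sum_k|\hat\rho(\varepsilon k)|^2\lesssim\varepsilon^{-3}$,
$$
\mathbb E|\Xi_\varepsilon(t,x)-\Xi_\varepsilon(t',x')|^2\lesssim\varepsilon^{-3}\big(|t-t'|+|x-x'|^2\big). \tag{A.1}
$$

**Lemma A.1.** $|\Xi_\varepsilon-\Xi_{\varepsilon'}|_*\to0$ in probability as $\varepsilon,\varepsilon'\to0$.

*Proof.* For $\delta=t-s$,
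$$
\mathbb E\Big|\int_s^t\hat\Xi_k(r)\,dr\Big|^2\lesssim\min\{\delta^2\mu_k^{-1},\,\delta\mu_k^{-2}\}\le\delta^{1.49}\mu_k^{-1.51}.
$$
Let $I(x)=\int_s^t(\Xi_\varepsilon-\Xi_{\varepsilon'})(r,x)\,dr$, and let
$$
\eta=\sum_k(1+|k|)^{-3.01}|\hat\rho(\varepsilon k)-\hat\rho(\varepsilon'k)|^2,
$$
which tends to zero. Then
$$
\mathbb E|I(x)|^2\lesssim\eta\,\delta^{1.49},\qquad\mathbb E|I(x)-I(x')|^2\lesssim\eta\,\delta^{1.49}|x-x'|^{0.01}.
$$
The field $I$ is Gaussian. Kolmogorov's criterion in $x$ therefore bounds every $L^p(\Omega)$ norm of $\|I\|_\infty$ by $C_p\eta^{1/2}\delta^{0.745}$. Since $0.745>0.74$, Kolmogorov's criterion in time completes the proof. ∎

### A.2 The Gaussian field with Dirichlet conditions

**Lemma A.2.** For each $D$ and $t$, $\Psi^D_\varepsilon(t)$ converges in probability in $\mathcal E$. The limit is given by
$$
\langle\varphi,\Psi^D(t)\rangle=\int_{\mathbb T\times[0,t]}P^D_{t-s}\varphi(y)\,W(dy,ds).
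$$

*Proof.* Convergence against each test function follows from the Itô isometry. Let $K_j$ be the convolution kernel of $\Delta_j$. Since $|P_s^D\varphi|\le P_s|\varphi|$,
$$
\mathbb E|\Delta_j\Psi^D_\varepsilon(t,x)|^2\le\int_0^t\big\|P_s|K_j|\big\|_{L^2}^2\,ds\lesssim\int_0^t\min\{8^j,\,1+s^{-3/2}\}\,ds\lesssim2^j .
$$
Gaussian moment bounds and the Besov embedding show that $\mathbb E\|\Psi^D_\varepsilon(t)\|_{-0.505}$ is bounded in $\varepsilon$. The embedding of $\mathcal C^{-0.505}$ in $\mathcal E$ is compact, and the lemma follows. ∎
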